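# Weak-field stationary extensions are global minimizers in Bartnik's mass problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Z. An showed that the critical points of the ADM mass with fixed Bartnik boundary data are the stationary initial data. We prove that maximal stationary vacuum data close to a Euclidean exterior region are the unique *global* minimizers of the ADM energy among maximal extensions that satisfy the dominant energy condition and a lower bound on enclosing area. The competitors need not be close to the stationary data in any sense. In particular, Bartnik's mass minimizer conjecture holds for all time-symmetric data near those of a Euclidean domain.

## 1. Introduction

### 1.1 Known results

Bartnik's quasi-local mass is the infimum of the ADM masses of the admissible extensions of given boundary data. Bartnik conjectured that it is attained by a stationary vacuum extension [6]. In the time-symmetric case, he conjectured that there is a unique minimizer and that it is static [7, Conjecture 5].

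*Necessary conditions.* An [1] proved that the solutions of the constraint equations with fixed Bartnik data form a Banach manifold. She also proved that the critical points of the ADM mass on it, when the mass is positive, are the data with an asymptotically timelike generalised Killing field. This extended work of Corvino [10] and Anderson–Jauregui [4]. Building on Huang–Lee [16], Hirsch and Huang [14] proved that local minimizers with positive mass are vacuum and strongly stationary. These results do not produce a minimizer.

*Local minimality.* An and Huang [2, 3] constructed static vacuum extensions of near-Euclidean time-symmetric data. In [3] they proved that such an extension minimizes the mass among time-symmetric extensions *in a small $C^{2,\alpha}_{-q}$ neighbourhood of it*.

*Global minimality.* Minimizers need not exist [4]. As far as I know, the only global minimizers previously identified in dimension three are flat or Schwarzschild, by the positive mass theorem and [8, 17]. Near the round sphere, Wiygul computed the Bartnik mass to first order [19] and bounded it from above to second order [20].

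We pass from criticality and local minimality to global minimality, and we allow $K\neq0$.

### 1.2 Statements

Fix $\alpha\in(0,1)$, $q\in(\frac12,1)$, and a bounded connected open set $\Omega\subset\mathbb R^3$ with smooth connected boundary $\Sigma$. Let $\bar M=\mathbb R^3\setminus\Omega$, and let $\delta$ be the Euclidean metric. For initial data $(g,K)$ put
$$p=K-(\operatorname{tr}K)g,\qquad \mu=\tfrac12\big(R-|K|^2+(\operatorname{tr}K)^2\big),\qquad J=\operatorname{div}p .$$
The Bartnik data are $(g|_{T\Sigma},H,\operatorname{tr}_\Sigma K,\omega)$, where $\omega=K(\nu,\cdot)|_{T\Sigma}$ and the unit normal $\nu$ points toward infinity. The ADM energy-momentum is $(E,P)$.

**Definition.** An *$\varepsilon$-stationary exterior* is a vacuum initial data set $(\bar M,\bar g,\bar K)$ with $\operatorname{tr}\bar K=0$ and a generalised Killing field $(u,X)$, such that
$$\|(\bar g-\delta,\;u-1,\;X)\|_{C^{2,\alpha}_{-q}}+\|\bar K\|_{C^{2,\alpha}_{-1-q}}\le\varepsilon .\tag{1}$$
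As in [1], "generalised Killing" means that the first variation of $\int(u\mu+J(X))\,dV$ at $(\bar g,\bar K)$ vanishes for all variations compactly supported in the interior of $\bar M$. Barred quantities refer to this data set.

**Definition.** An *extension* is an initial data set $(M,g,K)$ with $\partial M=\Sigma$ and the following properties.

* $N=\Omega\cup M$ is diffeomorphic to $\mathbb R^3$, as in [1, 4].
* $(g,K)$ is $C^{2,\alpha}\times C^{1,\alpha}$ up to $\Sigma$. In some chart at infinity, $(g-\delta,K)\in C^{2,\alpha}_{-q'}\times C^{1,\alpha}_{-1-q'}$ for some $q'\in(\frac12,1)$.
* $\operatorname{tr}K=0$, $\mu\ge|J|$ and $\mu\in L^1$.
* $g|_{T\Sigma}=\bar g|_{T\Sigma}$ and $\bar H-H\ge\big((\operatorname{tr}_\Sigma K-\operatorname{tr}_\Sigma\bar K)^2+|\omega-\bar\omega|^2\big)^{1/2}$.

The last condition holds in particular when the Bartnik data agree.

Some further condition is needed to prevent hiding $\Sigma$ behind a small neck. Let $\mathcal A(g)$ be the least area needed to enclose $\Sigma$, that is, the infimum of the perimeters of bounded subsets of $N$ containing $\Omega$.

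**Theorem A.** *For every $a>0$ there is $\varepsilon_0=\varepsilon_0(\Omega,\alpha,q,a)>0$ with the following property. Let $(\bar M,\bar g,\bar K)$ be an $\varepsilon$-stationary exterior with $0<\varepsilon\le\varepsilon_0$, and let $(M,g,K)$ be any extension with $\mathcal A(g)\ge a$.*

*(a) We have $E\ge\bar E$. Equality holds if and only if there is an isometry $(M,g)\to(\bar M,\bar g)$ that is the identity on $\Sigma$ and takes $K$ to $\bar K$.*

*(b) Given $\beta_0\in(0,1)$, there is $\Lambda>0$ such that, after decreasing $\varepsilon_0$, the following holds. If $\bar P=0$, $\bar E\ge\Lambda\varepsilon^2$ and $|P|\le\beta_0E$, then $\sqrt{E^2-|P|^2}\ge\bar E$, with the same equality case.*

For example, suppose $0\in\Omega$. Both parts apply to the Boyer–Lindquist slice of any Kerr spacetime of mass $m>0$, taken outside $\lambda\Omega$ with $\lambda$ large. After rescaling, $\varepsilon=O(1/\lambda)$ and $\bar E=m/\lambda$.

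Now let $g_\Omega$ be a metric on $\overline\Omega$. Its time-symmetric Bartnik mass is the infimum of $E$ over the extensions with $K=0$, $g|_{T\Sigma}=g_\Omega|_{T\Sigma}$ and $H\le H_{g_\Omega}$ that satisfy a no-horizon condition. We treat the two usual conditions.

* **(N1)** The glued manifold $(\Omega,g_\Omega)\cup(M,g)$ contains no horizon, meaning no compact boundary that minimizes area in a neighbourhood of itself.
* **(N2)** $\Sigma$ is outer-minimizing: $\mathcal A(g)=|\Sigma|$. In this case we assume that $\Sigma\subset\mathbb R^3$ is strictly star-shaped and has positive mean curvature.

**Theorem B.** *If $\|g_\Omega-\delta\|_{C^{2,\alpha}(\overline\Omega)}$ is sufficiently small, then under either (N1) or (N2) the Bartnik mass of $(\Omega,g_\Omega)$ is attained. The minimizer is unique up to isometry fixing $\Sigma$. It is static vacuum, with a positive potential tending to $1$.*

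By scaling, Theorem B applies to all sufficiently small geodesic balls about a point of any smooth Riemannian 3-manifold. Thus the mass of the static extension, which Wiygul [20] expanded to fifth order in the radius to obtain an upper bound, is exactly the Bartnik mass.

We make no claim about strong fields or about non-maximal competitors.

### 1.3 Method and quoted results

We start from the harmonic-function mass inequality (Q1) below. We add a small multiple of the constraints, chosen so that the stationary data become a critical point of a first-order Lagrangian that is convex in the derivatives. The added term is cut off to the region where the harmonic functions form nearly orthonormal coordinates. The idea of isolating this region comes from Dong and Song [11]. The main point is that every error is bounded by $C\varepsilon$ times the coercive term, including the errors from the uncontrolled region. So the final inequality has no loss.

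Besides standard elliptic and geometric measure theory, we use the following results.

**(Q1)** (Bray–Kazaras–Khuri–Stern [9, Theorem 1.2], with empty boundary.) Take a smooth asymptotically flat metric on $\mathbb R^3$ with integrable scalar curvature of any sign. If $x$ is harmonic and asymptotic to a coordinate function, then
$$16\pi E\ge\int\Big(\frac{|\nabla^2x|^2}{|\nabla x|}+R|\nabla x|\Big)dV.$$

**(Q2)** (Bray [8].) If a smooth asymptotically flat 3-manifold with $R\ge0$ has compact, minimal, outer-minimizing boundary of area $A$, then $E\ge\sqrt{A/16\pi}$.

**(Q3)** (Friesecke–James–Müller [12].) For $v\in W^{1,2}(\Omega;\mathbb R^3)$ there is $O\in SO(3)$ with $\|dv-O\|_{L^2}\le C\|\operatorname{dist}(dv,SO(3))\|_{L^2}$.

**(Q4)** (An–Huang: [2] for star-shaped $\Sigma$, [3, Theorem 2] in general.) Data $(\gamma,H)$ at small $C^{2,\alpha}\times C^{1,\alpha}$ distance $d$ from the Euclidean data of $\Sigma$ are induced by a static vacuum pair $(\bar g,u)$ on $\bar M$ with $\|(\bar g-\delta,u-1)\|_{C^{2,\alpha}_{-q}}\le Cd$. This is used only for Theorem B.

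Throughout, $c,C>0$ and the constants in $O(\cdot)$ depend only on $\Omega,\alpha,q,a$, unless stated otherwise. In particular they do not depend on the extension. We take $\varepsilon$ small and write $\rho=(1+|y|^2)^{1/2}$ on $\mathbb R^3$.

## 2. Preliminaries

From now on we use the variables $(g,p)$ and *define*
$$2\mu=R-|p|^2,\qquad J=\operatorname{div}p .$$
The true energy density is $\mu+\frac14(\operatorname{tr}p)^2$. So nothing changes for maximal data, or for first variations at maximal data.

### 2.1 The background

Extend $\bar g-\delta$, $\bar p$, $u-1$ and $X$ to $\mathbb R^3$ by a bounded extension operator. Then $\bar\mu$ and $\bar J$ vanish outside $\Omega$. Inside $\Omega$ they are $O(\varepsilon)$ and satisfy no sign condition.

The Laplacian maps $C^{3,\alpha}_{1-q}$ onto $C^{1,\alpha}_{-1-q}$. Hence $\bar g$ has global harmonic coordinates within $C\varepsilon$ of the identity in $C^{3,\alpha}_{1-q}$. Transport everything, including $\Omega$, by this diffeomorphism. We may then assume that *the Cartesian coordinates $y^i$ are $\bar g$-harmonic*, and that (1) holds on $\mathbb R^3$ with $C\varepsilon$ in place of $\varepsilon$. The new $\Omega$ is $C^{3,\alpha}$-close to the old one, so the constants in the Poincaré, Sobolev and trace inequalities and in (Q3) are uniform.

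**Lemma 1.** *Let $g$ be a metric on $\mathbb R^3$ with $g-\delta\in C^2_{-q}$ and $R\in L^1$. Let $x=b\cdot y$ with $|b|=1$. Then*
$$16\pi E=\int\Big(\frac{|\nabla^2x|^2-(\Delta x)^2}{|\nabla x|}+R|\nabla x|\Big)dV .$$

*Proof.* We may take $x=y^3$. Let $f=|\nabla x|$, and let $\gamma$ and $\mathcal K$ be the induced metric and Gauss curvature of the level planes. The Bochner formula and the Gauss equation read
$$f\Delta f=|\nabla^2x|^2-|\nabla f|^2+\operatorname{Ric}(\nabla x,\nabla x)+\langle\nabla x,\nabla\Delta x\rangle,$$
$$2\operatorname{Ric}(\nabla x,\nabla x)=f^2(R-2\mathcal K)+(\Delta x)^2-|\nabla^2x|^2+2|\nabla f|^2-2f^{-1}\Delta x\,\langle\nabla f,\nabla x\rangle .$$
So the integrand in the lemma equals $2\operatorname{div}(\nabla f-f^{-1}\Delta x\,\nabla x)+2\mathcal Kf$.

Let $A,B\in\{1,2\}$. The structure equation for the orthonormal frame $\gamma^{-1/2}\partial_A$ gives
$$2\mathcal Kf\sqrt{\det g}=2\mathcal K\sqrt{\det\gamma}=\partial_A\varpi^A,\qquad \varpi^A=\partial_Bg_{AB}-\partial_Ag_{BB}+o(\rho^{-2}).$$
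The integral is therefore the Euclidean flux at infinity of a vector field $\Phi$. Up to $o(\rho^{-2})$,
$$\Phi^A=\partial_Bg_{AB}-\partial_Ag_{BB}-\partial_Ag_{33},\qquad \Phi^3=2\partial_Ag_{A3}-\partial_3g_{AA}.$$
This differs from the ADM field $\partial_jg_{ij}-\partial_ig_{jj}$ by $(-\partial_3g_{A3},\,\partial_Ag_{A3})$. The difference is divergence free on $\mathbb R^3$, so it has zero flux. ∎

In particular $|\bar E|\le C\varepsilon$.

### 2.2 The glued manifold

Given an extension, put $(g,p)=(\bar g,\bar p)$ on $\Omega\subset N$. Glue using collars in which the unit normals match. Then $g$ is Lipschitz and piecewise $C^{2,\alpha}$.

In any chart in which $g$ is continuous and piecewise $C^2$, we have off $\Sigma$
$$R=\operatorname{div}V+Q,\qquad V^i=g^{ij}g^{kl}(\partial_kg_{jl}-\partial_jg_{kl}).$$
Here $Q$ is a quadratic form in $\partial g$ whose coefficients are smooth in $g$.

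The jump of $\partial_kg_{ij}$ across $\Sigma$, outside minus inside, has the form $\nu_kb_{ij}$. The jump of $H$ is then $\frac12\operatorname{tr}_\Sigma b$, and the jump of $\langle V,\nu\rangle$ is $-\operatorname{tr}_\Sigma b=2(\bar H-H)$. Define the measures
$$\boldsymbol\mu=\mu\,dV+(\bar H-H)\,dA_\Sigma,\qquad \mathbf J=J\,dV+\big(p(\nu,\cdot)-\bar p(\nu,\cdot)\big)dA_\Sigma .$$
For a Lipschitz function $\phi$ and vector field $W$ compactly supported in such a chart, the divergence theorem gives
$$2\int\phi\,d\boldsymbol\mu=\int\big(-V(\phi)+\phi(Q-|p|^2)\big)dV,\qquad \int d\mathbf J(W)=-\int\langle p,\nabla W\rangle\,dV.\tag{2}$$
Since $p(\nu,\nu)=-\operatorname{tr}_\Sigma K$, the definition of an extension gives
$$\boldsymbol\mu\ge|\mathbf J|\quad\text{on }M\text{, including }\Sigma.\tag{3}$$

We use Miao's smoothing [18] in the following form. There are smooth, uniformly Lipschitz metrics $g_j$ such that:

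* $g_j\to g$ uniformly, in $C^2_{\rm loc}(N\setminus\Sigma)$, and in $C^2_{-6}$ near infinity;
* $R(g_j)$ is bounded below independently of $j$.

To obtain them, mollify $g$ at scale $1/j$ near $\Sigma$ and approximate finely in $C^2$ elsewhere. Near $\Sigma$, $R(g_j)$ differs by a bounded function from the mollification of the nonnegative measure $2(\bar H-H)dA_\Sigma$. The metrics $g_j$ have energy $E$. By (2) and the lower bound, $R(g_j)dV_j\to2\boldsymbol\mu+|p|^2dV$ weakly as measures.

Let $F=(x^1,x^2,x^3):N\to\mathbb R^3$ consist of $g$-harmonic functions asymptotic to the coordinates at infinity [5]. By transmission regularity, $F$ is $C^1$ and piecewise $C^{3,\alpha}$. It is proper, and it is an asymptotically flat chart near infinity.

These properties survive composition with an isometry of $\mathbb R^3$. *We choose this isometry to minimize $\|F-\mathrm{id}\|_{W^{1,2}(\Omega)}$.* Put
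$$\xi=F|_\Omega-\mathrm{id},\qquad e=\frac13\sum_i\frac{|\nabla^2x^i|^2}{|\nabla x^i|},\qquad n=\frac13\sum_i|\nabla x^i| .$$
The quotients are taken to be $0$ at critical points.

**Lemma 2.** *For $x=b\cdot F$ with $|b|=1$,*
$$16\pi E\ge\int_N\Big(\frac{|\nabla^2x|^2}{|\nabla x|}+|\nabla x||p|^2\Big)dV+2\int_N|\nabla x|\,d\boldsymbol\mu .$$
*Consequently,*
$$16\pi E\ge\int_N(e+n|p|^2)\,dV+2\int_Nn\,d\boldsymbol\mu .\tag{4}$$

*Proof.* Let $x_j$ be $g_j$-harmonic with $x_j-x\to0$ at infinity. Then $\Delta_{g_j}(x_j-x)=(\Delta_g-\Delta_{g_j})x$. The right side tends to zero in every $L^r_{\rm loc}$ with $r<\infty$, and in $C^0_{-6}$ near infinity. So $x_j\to x$ in $W^{2,r}_{\rm loc}$ and $dx_j\to dx$ uniformly. Apply (Q1) to $g_j$, and use Fatou's lemma for the Hessian term. ∎

## 3. A uniform Poincaré inequality

This section contains the only use of the hypothesis $\mathcal A(g)\ge a$.

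Let $\sigma\in C^3(\overline\Omega)$ be positive in $\Omega$ and equal to the Euclidean distance to $\Sigma$ near $\Sigma$. Extend it by zero, so that $\sigma^2\in C^{1,1}(\mathbb R^3)$. Fix a smooth compact domain $\Omega'\subset\Omega$ so large that $\Delta_{\bar g}\sigma^2\ge1$ on $\Omega\setminus\Omega'$. We need two facts about bounded sets $G\supset\Omega'$.

**(P1)** *$\operatorname{Per}_g(G)\ge c\,\mathcal A(g)$.*

Indeed, $1-1_G$ vanishes on $\Omega'$. By the Poincaré and trace inequalities in $BV(\Omega)$, its trace on $\Sigma$ has $L^1$ norm at most $C\operatorname{Per}(G)$. Hence $\operatorname{Per}(G\cup\Omega)\le C\operatorname{Per}(G)$.

**(P2)** *Take a continuous metric on $N$ that is uniformly equivalent to $\delta$ on a fixed neighbourhood of $\Omega'$. Let $G$ have least perimeter among bounded sets containing $\Omega'$. If $\partial G$ meets $\Omega'$, then $\operatorname{Per}(G)\ge c_0$, where $c_0>0$ depends only on $\Omega'$, the neighbourhood and the equivalence constants.*

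To see this, let $B_r$ be small Euclidean balls about a contact point, and let $v(r)=|B_r\setminus G|>0$. Comparison with $G\cup B_r$ and the isoperimetric inequality give $v^{2/3}\le Cv'$, so $v\ge cr^3$. Also $|B_r\cap G|\ge|B_r\cap\Omega'|\ge cr^3$. Now apply the relative isoperimetric inequality at a fixed radius.

**Proposition 3.** *There is $E_0=E_0(\Omega,\alpha,q,a)>0$ such that, if $\mathcal A(g)\ge a$ and $E\le E_0$, then*
$$\int_\Omega f^2\le C\int_N|\nabla f|^2dV\tag{5}$$
*for every locally Lipschitz $f$ on $N$ tending to $0$ at infinity.*

*Proof.* Multiply the metric on $\Omega$ by $(1-C_1\varepsilon\sigma^2)^4$, with $C_1$ a large fixed constant. This does not change the metric or the mean curvature on $\Sigma$, and it makes $R\ge0$ on $\Omega\setminus\Omega'$. On $M$ we already have $R=2\mu+|p|^2\ge0$.

Smooth this metric as in §2.2. Outside $\Omega'$, the negative part of the scalar curvature tends to zero in every $L^r$ with $1\le r<\infty$. Remove it by the conformal correction of [18, §4], whose factor tends uniformly to $1$ and whose effect on the energy tends to $0$. We obtain a smooth metric $\hat g$ with
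$$\tfrac12g\le\hat g\le2g,\qquad R(\hat g)\ge0\ \text{ on }N\setminus\Omega',\qquad \hat E\le2E_0 .$$

Let $\psi$ be the $\hat g$-capacitary potential of $\Omega'$, equal to $1$ on $\Omega'$, and put $4\pi\kappa=\int|\nabla\psi|^2_{\hat g}\,d\hat V$. For $t\in(0,1]$ let
$$g_t=\big(t+(1-t)\psi\big)^4\hat g .$$
Outside $\Omega'$ this metric is smooth, with $R\ge0$. After rescaling the chart it is asymptotically flat, with energy
$$t^2\hat E+2t(1-t)\kappa\le2E_0+\kappa.$$
The weak Harnack inequality for the supersolution $\psi$ gives $\psi\ge c$ on a fixed neighbourhood of $\Omega'$ in $\Omega$. So (P2) applies to $g_t$, with $c_0$ independent of $t$, of $E_0$ and of the extension.

Let $A(t)$ be the least $g_t$-perimeter of a bounded set containing $\Omega'$. It is attained, because large coordinate spheres are convex, and it is continuous in $t$. By (P1), $A(1)\ge ca$. Testing with the coordinate sphere of radius $1/t$ shows that $A(t)\to0$ as $t\to0$.

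Choose $t$ with $A(t)=a_1:=\min(ca,c_0/2)$. By (P2), the minimizing boundary avoids $\Omega'$. It is therefore a smooth outer-minimizing minimal surface enclosing $\Omega'$. By (Q2),
$$\sqrt{a_1/16\pi}\le2E_0+\kappa .$$
With $E_0=\frac13\sqrt{a_1/16\pi}$, we get $\kappa\ge E_0$.

Finally, let $f_\Omega$ be the mean of $f$ over $\Omega$, and fix $\vartheta\in C_c^\infty(\Omega)$ equal to $1$ on $\Omega'$. The function $f-\vartheta(f-f_\Omega)$ equals $f_\Omega$ on $\Omega'$ and tends to $0$ at infinity. The variational definition of capacity and the Poincaré inequality on $\Omega$ give $\kappa f_\Omega^2\le C\int_N|\nabla f|^2$. This implies (5). ∎

We take $\varepsilon$ so small that $\bar E<E_0$. Theorem A(a) is then trivial if $E>E_0$. *Through Proposition 8 we assume $\mathcal A(g)\ge a$ and $E\le E_0$.*

The functions $f_i=(|\nabla x^i|^{1/2}-2)_+$ are Lipschitz and compactly supported, and $|\nabla f_i|^2\le e$. By (3), (4) and (5),
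$$\int_Ne\le16\pi E_0+C\varepsilon\int_\Omega n\le C+C\varepsilon\int_Ne .$$
The first inequality shows that $\int_Ne$ is finite. Hence
$$\int_Ne\,dV\le C.\tag{6}$$

## 4. A Lagrangian for which the background is critical

In a chart formed by the $x^i$, we have $(\nabla^2x^i)_{jk}=-\Gamma^i_{jk}$ and $|\nabla x^i|^2=g^{ii}$. Thus $n=n(g)$ is a smooth function of the matrix $g$, and $e=e(g,\partial g)$ is a *positive definite* quadratic form in $\partial g$. We use these expressions for arbitrary $(g,\partial g)$, and write $n'$ for the derivative of $n$ at $\bar g$.

On $\mathbb R^3$ put $w=n(\bar g)-u$, so that $\|w\|_{C^2_{-q}}\le C\varepsilon$. With $\zeta=(\partial g,p)$, define
$$L(y,g,\zeta)=\Big[e+n|p|^2-V(w)+w(Q-|p|^2)+2\langle p,\nabla X\rangle\Big]\sqrt{\det g}.$$

This is the sum of a quadratic form and a linear form in $\zeta$. Suppose $|g-\delta|\le\frac14$. The quadratic form is uniformly positive definite, because $w$ and $X$ are $O(\varepsilon)$, and its $g$-derivatives are bounded. The coefficients of the linear form are linear in $(\partial w,\partial X)$, so they and their $g$-derivatives are $O(\varepsilon\rho^{-1-q})$. The same bound holds for $\bar\zeta=(\partial\bar g,\bar p)$. Expanding about the background therefore gives
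$$L\ge\bar L+L_1\cdot(g-\bar g)+L_2\cdot(\zeta-\bar\zeta)+c|\zeta-\bar\zeta|^2-C\varepsilon\rho^{-2}|g-\bar g|^2.\tag{7}$$
Here $\bar L,L_1,L_2$ are the value and the first derivatives of $L$ at the background, and
$$|\bar L|+|L_1|\le C\varepsilon^2\rho^{-2-2q},\qquad|L_2|\le C\varepsilon\rho^{-1-q}.\tag{8}$$
For symmetric tensors $k,l$ on $\mathbb R^3$, write $L'(k,l)=L_1\cdot k+L_2\cdot(\partial k,l)$.

**Lemma 4.** *We have*
$$\int\bar L\,dy=16\pi\bar E-2\int_\Omega\big(u\bar\mu+\bar J(X)\big)d\bar V.\tag{9}$$
*Moreover, there are tensors $S,T$ on $\mathbb R^3$, vanishing outside $\Omega$, with $\|S\|_{C^0}+\|T\|_{C^1}\le C\varepsilon$, such that*
$$\int L'(k,l)\,dy=-2\int_\Omega n'(k)\bar\mu\,d\bar V-\int_\Omega(S\cdot k+T\cdot l)\,dy,\tag{10}$$
$$\int_\Omega(S\cdot\mathcal L_W\bar g+T\cdot\mathcal L_W\bar p)\,dy=-2\int_\Omega\big(W(u)\bar\mu+\bar J([W,X])\big)d\bar V.\tag{11}$$
*Identity (10) holds whenever $l\in L^2$ and $k$ is locally Lipschitz, tends to $0$ at infinity and has $\partial k\in L^2$. Identity (11) holds for every vector field $W$ of Sobolev class $H^1(\Omega)$.*

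*Proof.* Let $(g,p)=(\bar g+tk,\bar p+tl)$, with $k,l$ smooth and compactly supported. Integrate by parts as in (2). There is no term at infinity, because $2q>1$. Then apply Lemma 1 to $y^1,y^2,y^3$. This gives
$$\begin{aligned}\int L\,dy&=\int\big(e+n|p|^2+2w\mu-2J(X)\big)dV\\&=16\pi\bar E+\frac13\sum_i\int\frac{(\Delta_gy^i)^2}{|\nabla y^i|}dV-2\int\big((n(g)-w)\mu+J(X)\big)dV .\end{aligned}$$
The middle term is $O(t^2)$ as $t\to0$, and $n(\bar g)-w=u$. Setting $t=0$ gives (9).

Define $S,T$ by writing the first variation of $2\int(u\mu+J(X))dV$ as $\int(S\cdot k+T\cdot l)\,dy$. Differentiating the last display at $t=0$ gives (10). It extends to the stated class by density, using (8) and Hardy's inequality.

The tensors $S,T$ vanish outside $\Omega$ because $(u,X)$ is generalised Killing there. The tensor $S$ involves at most two derivatives of $(\bar g,u)$ and one derivative of $(\bar p,X)$, and it vanishes for the flat data. Up to raising indices, $T=-(2u\bar p+\mathcal L_X\bar g)\sqrt{\det\bar g}$. So the bounds follow from (1).

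The integral $2\int(u\mu+J(X))dV$ is unchanged when all of $g,p,u,X$ are pulled back by the flow of a smooth compactly supported vector field $W$. Differentiating along the flow gives
$$\int(S\cdot\mathcal L_W\bar g+T\cdot\mathcal L_W\bar p)\,dy+2\int\big(W(u)\bar\mu+\bar J([W,X])\big)d\bar V=0 .$$
This holds for arbitrary smooth $(\bar g,\bar p,u,X)$, and so for ours by $C^2$ approximation. For our data both integrands vanish outside $\Omega$. Identity (11) follows by density. ∎

## 5. Reduction to a single sheet

The map $F$ may have critical points and need not be injective. Where $dF$ is invertible, $F$ is a local chart. From now on, the components of $g$ and $p$, the derivative $\partial$, and $V,Q$ refer to these charts. We set $|g-\delta|=\infty$ where $dF$ is singular. On $N$, the symbol $\rho$ means $\rho\circ F$.

Let $U=\{|g-\delta|<\frac14\}\subset N$. On $U$ put
$$h=g-\bar g\circ F,\qquad s=p-\bar p\circ F .$$
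Our measure of distance from the background is the finite quantity
$$D=\int_U\big(|\partial h|^2+|s|^2\big)dV+\int_{N\setminus U}e\,dV .$$

We may assume $|\bar g-\delta|\le\frac1{20}$. Define three locally Lipschitz functions on $N$.

* $\eta\in[0,1]$ is a fixed Lipschitz function of $|g-\delta|$. It equals $1$ on $U$ and $0$ where $|g-\delta|\ge\frac13$.
* $\tau=\min(|h|,\frac18)$ on $U$, and $\tau=\frac18$ off $U$. It is constant near $\partial U$, since $|h|\ge\frac15$ on $\partial U$.
* $\chi\in[0,1]$ is a fixed Lipschitz function of $\tau$. It equals $1$ for $\tau\le\frac1{16}$ and $0$ for $\tau=\frac18$. Its support lies in $U$.

Since $|\partial g|^2\le Ce$ where $|g-\delta|\le\frac13$, we have
$$\int_N\big(|\nabla\eta|^2+|\nabla\tau|^2+|\partial(\chi h)|^2\big)dV\le CD.\tag{12}$$

**Lemma 5.** *There are an open set $Y\subset\mathbb R^3$ with compact complement $Z$, and a locally Lipschitz symmetric tensor $k$ on $\mathbb R^3$ with $|k|\le1$, such that the following hold. The map $F$ sends $N_0:=U\cap F^{-1}(Y)$ bijectively onto $Y$. On $N_0$ we have $\chi=1$ and $k\circ F=h$. Finally,*
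$$\int_Z\rho^{-2}dy+\int_{U\setminus N_0}\rho^{-2}dV+\int_{\mathbb R^3}\big(|\partial k|^2+\rho^{-2}|k|^2\big)dy\le CD.\tag{13}$$

*Proof.* For a locally Lipschitz function $f$ supported in $\{|g-\delta|\le\frac13\}$, set
$$f^\sharp(y)=\Big(\sum_{F(z)=y}f(z)^2\Big)^{1/2}.$$
The map $F$ is proper and is a local diffeomorphism near the support of $f$. So the sum is locally a finite sum over branches of $F^{-1}$. Hence $f^\sharp$ is locally Lipschitz, and $|\partial f^\sharp|^2\le\sum|\partial f|^2$ by Cauchy–Schwarz. The area formula gives
$$\int|\partial f^\sharp|^2dy\le C\int_N|\nabla f|^2dV,$$
however many branches there are.

Put $\theta=\eta^\sharp$ and $\varphi=(\eta\tau)^\sharp$. Near infinity $\theta=1$ and $\varphi\to0$. Hardy's inequality on $\mathbb R^3$ and (12) give
$$\int\Big(|\partial\theta|^2+\rho^{-2}\big((\theta-1)^2+\varphi^2\big)\Big)dy\le CD.\tag{14}$$

Let $Y=\{|\theta-1|<\frac1{10},\ \varphi<\frac1{100}\}$, and take $y\in Y$. The preimages of $y$ outside $U$ have $\tau=\frac18$, so they contribute at most $64\varphi^2<\frac1{100}$ to $\theta^2$. Each preimage in $U$ contributes exactly $1$. Hence there is exactly one preimage in $U$. At that point $\tau<\frac1{100}$, so $\chi=1$.

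On $Z$ we have $1+\theta^2\le C\big((\theta-1)^2+\varphi^2\big)$. Every $y$ has at most $\theta(y)^2$ preimages in $U$. So (14) bounds the first two terms of (13).

Let $\varsigma$ be a Lipschitz cutoff equal to $1$ on $[0,1.1]$ and to $0$ on $[1.3,\infty)$. Put
$$k(y)=\varsigma(\theta(y))\sum_{F(z)=y}(\chi h)(z).$$
On the open set $\{\theta<\sqrt2\}$, each fibre has at most one point in $U$. Hence $|k|\le\frac18$ and
$$|\partial k|^2\le C|\partial\theta|^2+C\sum|\partial(\chi h)|^2.$$
Also $k\circ F=h$ on $N_0$, so $k\to0$ at infinity. The remaining bound follows from (12), (14) and Hardy's inequality. ∎

Define $l$ on $\mathbb R^3$ by $l\circ F=s$ on $N_0$ and $l=0$ on $Z$. Then $\|l\|_{L^2}^2\le CD$.

## 6. The interior terms

On $\Omega$ the competitor coincides with the background. So there $(h,s)$ comes only from the change of coordinates $F=\mathrm{id}+\xi$. In the Cartesian coordinate $z$ of $\Omega$, we have on $\Omega\cap U$
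$$dF^{T}g\,dF=\bar g(z),\qquad dF^{T}p\,dF=\bar p(z).\tag{15}$$
In particular, $dF$ and $dF^{-1}$ are uniformly bounded on $\Omega\cap U$. Put $\Omega_0=\Omega\cap N_0$ and $\Xi=|\xi|+|d\xi|$.

**Lemma 6.** $\displaystyle\int_\Omega\Xi^2+\int_{\Omega\setminus\Omega_0}(1+\Xi)\le CD$.

*Proof.* Applying (5) to $\tau$ gives
$$|\Omega\setminus U|+\int_{\Omega\cap U}|h|^2\le CD .$$

Orient $N$ compatibly with $\Omega$. The function $\eta\operatorname{sign}\det dF$ is Lipschitz and equals a constant $o=\pm1$ near infinity. Its gradient has norm $|\nabla\eta|$. Apply (5) to its difference from $o$. It follows that, outside a subset of $\Omega$ of measure at most $CD$, we are in $U$ and $\det dF$ has sign $o$.

Let $\mathcal O$ be the component of $O(3)$ with determinant $o$. Outside the exceptional set, (15) gives
$$dF^TdF-I=(\bar g(z)-I)-dF^T(\bar g(F(z))-I)\,dF-dF^Th\,dF .$$
Hence $\operatorname{dist}(dF,\mathcal O)\le C(\varepsilon\Xi+|h|)$ there.

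On the exceptional set, $\operatorname{dist}^2(dF,\mathcal O)\le C(1+\sum f_i^4)$, with $f_i$ as in §3. These functions vanish on $U$. By the Sobolev inequality, (5) and (6),
$$\int_\Omega f_i^4\le C\Big(\int_{N\setminus U}e\Big)^2\le CD .$$

By (Q3) and the Poincaré inequality, some isometry $\mathcal I$ of $\mathbb R^3$ therefore satisfies
$$\|\mathcal I\circ F-\mathrm{id}\|^2_{W^{1,2}(\Omega)}\le CD+C\varepsilon^2\int_\Omega\Xi^2 .$$
By the normalization of $F$, the left side is at least $\|\xi\|_{W^{1,2}(\Omega)}^2$. Absorbing the last term gives $\int_\Omega\Xi^2\le CD$.

The set $\{|\xi|>1\}$ thus has measure at most $CD$. On the rest of $\Omega$ we have $\rho\circ F\le C$. So (13) and the bound on $|\Omega\setminus U|$ give $|\Omega\setminus\Omega_0|\le CD$. Finally, $\Xi\le1+\Xi^2$. ∎

On $U$, put $\hat w=w\circ F$ and $\hat X=dF^{-1}(X\circ F)$. Define
$$I_\Omega=2\int_\Omega\big((n-\chi\hat w)\bar\mu+\bar J(\chi\hat X)\big)d\bar V .$$

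**Lemma 7.** $\displaystyle\int_{\mathbb R^3}\big(\bar L+L'(k,l)\big)dy+I_\Omega=16\pi\bar E+O(\varepsilon D)$.

*Proof.* On $\Omega_0$, Taylor's formula and (15) give
$$h=-\mathcal L_\xi\bar g+O(\Xi^2),\qquad s=-\mathcal L_\xi\bar p+O(\Xi^2),\qquad\hat X=X+[\xi,X]+O(\Xi^2),$$
where the right sides are evaluated at $z$. They also give $|h|+|s|\le C\Xi$, and hence
$$n-\hat w=u\circ F+n(g)-n(\bar g\circ F)=u+\xi(u)-n'(\mathcal L_\xi\bar g)+O(\Xi^2).$$
On $\Omega\setminus\Omega_0$, the integrand of $I_\Omega$ and its first-order expansion are both $O(\varepsilon(1+\Xi))$. By Lemma 6,
$$I_\Omega=2\int_\Omega\Big(\big(u+\xi(u)-n'(\mathcal L_\xi\bar g)\big)\bar\mu+\bar J\big(X+[\xi,X]\big)\Big)d\bar V+O(\varepsilon D).\tag{16}$$

*The terms involving $k$.* Let $\mathcal M$ be the Hardy–Littlewood maximal function of $|\partial k|$, so that $\|\mathcal M\|_{L^2}^2\le CD$. We use the standard pointwise inequality [13]
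$$|k(y)-k(y')|\le C|y-y'|\big(\mathcal M(y)+\mathcal M(y')\big).$$
On $\Omega_0$ it gives
$$|k(z)-h(z)|=|k(z)-k(F(z))|\le C|\xi(z)|\big(\mathcal M(z)+\mathcal M(F(z))\big).$$
The map $F$ is injective on $\Omega_0$, with $|\det dF|$ bounded below. So the integral of the right side over $\Omega_0$ is at most $CD$. Together with $|k|\le1$ and Lemma 6, this yields
$$\int_\Omega|k+\mathcal L_\xi\bar g|\le CD.\tag{17}$$

*The term involving $l$.* Since $T$ is $C\varepsilon$-Lipschitz, a change of variables and Lemma 6 give
$$\int_{F(\Omega_0)}T\cdot l=\int_{\Omega_0}(T\circ F)\cdot s\,|\det dF|=-\int_\Omega T\cdot\mathcal L_\xi\bar p+O(\varepsilon D).$$
For the rest of $\mathbb R^3$ we use $|T|\le C\varepsilon\sigma$. Since $\sigma^2\in C^{1,1}(\mathbb R^3)$, on $\Omega_0$ we have
$$(\sigma^2\circ F)|\det dF|=\sigma^2+\partial_i(\sigma^2\xi^i)+O(\Xi^2).$$
Moreover $\int_\Omega\partial_i(\sigma^2\xi^i)=0$. By Lemma 6,
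$$\int_{\mathbb R^3\setminus F(\Omega_0)}\sigma^2=\int_\Omega\sigma^2-\int_{\Omega_0}(\sigma^2\circ F)|\det dF|\le CD .$$
Cauchy–Schwarz and $\|l\|_{L^2}^2\le CD$ now give
$$\int_\Omega T\cdot l=-\int_\Omega T\cdot\mathcal L_\xi\bar p+O(\varepsilon D).\tag{18}$$

Insert (17) and (18) into (10), and use (11) with $W=\xi$. We obtain
$$\int L'(k,l)\,dy=2\int_\Omega\Big(\big(n'(\mathcal L_\xi\bar g)-\xi(u)\big)\bar\mu-\bar J([\xi,X])\Big)d\bar V+O(\varepsilon D).$$
Adding (9) and (16), all the integrals over $\Omega$ cancel. ∎

## 7. Proofs of the theorems

**Proposition 8.** *If $\mathcal A(g)\ge a$ and $E\le E_0$, then $E-\bar E\ge cD$.*

*Proof.* On $U$ we have $n\ge c$, while $\hat w$ and $\hat X$ are $O(\varepsilon)$. Off $U$ we have $\chi=0$. Thus $n-\chi\hat w\ge|\chi\hat X|$ everywhere. By (3), the measure $(n-\chi\hat w)\boldsymbol\mu+\mathbf J(\chi\hat X)$ is nonnegative on $M$. So (4) implies
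$$16\pi E\ge\int_N(e+n|p|^2)\,dV+2\int_N\chi\hat w\,d\boldsymbol\mu-2\int_Nd\mathbf J(\chi\hat X)+I_\Omega .$$

All our charts are restrictions of $F$, so $V$ and $Q$ are globally defined on $U$. We may therefore apply (2), using a partition of unity. There is no term at infinity, because $q+q'>1$. Hence
$$16\pi E\ge\int_N\mathcal E\,dV+I_\Omega,$$
where
$$\mathcal E=e+n|p|^2-V(\chi\hat w)+\chi\hat w(Q-|p|^2)+2\langle p,\nabla(\chi\hat X)\rangle .$$
We estimate $\mathcal E$ on three sets.

*On $N\setminus U$* we have $\mathcal E\ge e$.

*On $U\setminus N_0$* we use $|\partial\chi|\le C|\partial h|\le C(|\zeta|+\rho^{-1})$. This gives
$$\mathcal E\ge c|\zeta|^2-C\varepsilon\big(|\zeta|^2+\rho^{-2}\big).$$
Since $|\bar\zeta|\le C\varepsilon\rho^{-1}$, after changing the constants we get
$$\mathcal E\ge c\big(|\partial h|^2+|s|^2\big)-C\varepsilon\rho^{-2}.$$

*On $N_0$* we have $\chi=1$, so $\mathcal E\,dV=L\,dy$. By (7),
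$$\int_{N_0}\mathcal E\,dV\ge\int_Y\big(\bar L+L'(k,l)\big)dy+c\int_{N_0}\big(|\partial h|^2+|s|^2\big)dV-C\varepsilon\int\rho^{-2}|k|^2dy .$$
By (8), $|\bar L+L'(k,l)|\le C\varepsilon(\rho^{-2}+|\partial k|^2)$ on $Z$. So by (13), replacing $Y$ by $\mathbb R^3$ costs at most $C\varepsilon D$.

Add the three estimates, and use (13) and Lemma 7. The result is
$$16\pi E\ge16\pi\bar E+cD-C\varepsilon D .$$
For small $\varepsilon$ this proves the proposition. ∎

### Proof of Theorem A(a)

Proposition 8 gives $E\ge\bar E$.

If $E=\bar E$, then $D=0$. By (12), $\tau$ is constant, and hence zero. Thus $U=N$, $h=0$ and $s=0$. By (14), $Y=\mathbb R^3$. So $F$ is a bijective isometry from $(N,g)$ to $(\mathbb R^3,\bar g)$ that takes $p$ to $\bar p$. By Lemma 6, $F$ is the identity on $\overline\Omega$. Its restriction to $M$ is the required isometry.

The converse is the coordinate invariance of the ADM energy [5]. ∎

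### Proof of Theorem A(b)

Here the constants may also depend on $\beta_0$. By (a), $E>0$. Put $\beta=|P|/E\le\beta_0$, and suppose that $E\sqrt{1-\beta^2}\le\bar E$. Then $E\le C\varepsilon\le E_0$, so all the preceding estimates apply. It suffices to show that $D=0$.

Let $|b|=1$ and $x=b\cdot F$. The divergence theorem gives
$$8\pi\,b\cdot P=\int_N\langle p,\nabla^2x\rangle\,dV+\int_Nd\mathbf J(\nabla x).$$
Add twice this identity to Lemma 2, complete the square as in [15], and use (3). We obtain
$$16\pi(E+b\cdot P)\ge\int_{N_0}\frac{\big|\nabla^2x+|\nabla x|\,p\big|^2}{|\nabla x|}\,dV+2\int_\Omega\big(|\nabla x|\bar\mu+\bar J(\nabla x)\big)d\bar V.\tag{19}$$
For the background, with $x=b\cdot y$ and with $\mathbb R^3$ in place of $N_0$, the right side equals $16\pi\bar E$. This follows from Lemma 1 and $\bar P=0$.

The first integrand in (19), multiplied by $\sqrt{\det g}$, is a nonnegative quadratic form in $\zeta$ with coefficients smooth in $g$. It is therefore at least its background value minus
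$$C|\bar\zeta|\big(|\zeta-\bar\zeta|+\rho^{-1}|h|\big).$$
Since $\|\bar\zeta\|_{L^2}\le C\varepsilon$, this error has integral at most $C\varepsilon\sqrt D$. The background integral over $Z$ is at most $C\varepsilon^2D$. The last integral in (19) differs from its background value by at most $C\varepsilon\int_\Omega|d\xi|\le C\varepsilon\sqrt D$. Choosing $b$ with $b\cdot P=-|P|$, we get
$$E-|P|\ge\bar E-C\varepsilon\big(\sqrt D+D\big).$$

Combine this with Proposition 8, using $1-\beta\ge1-\beta_0$:
$$\begin{aligned}\bar E\big(1-\tfrac12\beta^2\big)\ge E(1-\beta^2)&=(1-\beta)E+\beta(E-|P|)\\&\ge\bar E+cD-C\beta\varepsilon\big(\sqrt D+D\big)\\&\ge\bar E+\tfrac c2D-C_2\beta^2\varepsilon^2 .\end{aligned}$$
Take $\Lambda=2C_2$. Then $\bar E\ge\Lambda\varepsilon^2$ forces $D=0$. ∎

### Proof of Theorem B

We return to the original coordinates. Suppose $\|g_\Omega-\delta\|_{C^{2,\alpha}}\le d$. By (Q4), the Bartnik data of $g_\Omega$ have a static vacuum extension $(\bar g,u)$. With $\bar K=0$ and $X=0$, it is an $\varepsilon$-stationary exterior with $\varepsilon=Cd$. In particular $u>0$.

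By Theorem A(a), it remains to check that $\bar g$ is admissible and that every admissible extension has $\mathcal A(g)\ge a$ for a fixed $a>0$.

*Condition (N2).* Every admissible extension has $\mathcal A(g)=|\Sigma|_{g_\Omega}\ge\frac12|\Sigma|_\delta$.

The dilates $\lambda\Sigma$, $\lambda\ge1$, about the star centre foliate $\bar M$. They have positive $\bar g$-mean curvature when $\varepsilon$ is small. Their unit normal field therefore has positive divergence. The divergence theorem shows that $\Sigma$ is outer-minimizing for $\bar g$.

*Condition (N1).* In the manifold glued with $g_\Omega$, take a bounded set of least perimeter containing $\Omega'$. Its boundary must meet $\Omega'$, since otherwise it would be a horizon. By (P2), $\mathcal A(g)\ge c_0$.

For the static extension, match the normals by a diffeomorphism that is $C^2$-close to the identity. The glued metric $g_*$ on $\mathbb R^3$ is then Lipschitz, with $|g_*-\delta|+\rho|\partial g_*|\le Cd$. Hence, for small $d$, the quadratic form $\lambda^2g_*(\lambda y)$ is strictly increasing in $\lambda$. The homotheties $y\mapsto\lambda y$ with $\lambda<1$ therefore strictly decrease the area of every compact surface. So there is no horizon. ∎

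## References

1. Z. An, *On mass-minimizing extensions of Bartnik boundary data*, Comm. Anal. Geom. 31 (2023), 1353–1403; arXiv:2007.05452.
2. Z. An, L.-H. Huang, *Existence of static vacuum extensions with prescribed Bartnik boundary data*, Camb. J. Math. 10 (2022); arXiv:2103.15887.
3. Z. An, L.-H. Huang, *Strict stability of the ADM mass and static vacuum extensions*, arXiv:2609.28101.
4. M. Anderson, J. Jauregui, *Embeddings, immersions and the Bartnik quasi-local mass conjectures*, Ann. Henri Poincaré 20 (2019).
5. R. Bartnik, *The mass of an asymptotically flat manifold*, Comm. Pure Appl. Math. 39 (1986).
6. R. Bartnik, *New definition of quasilocal mass*, Phys. Rev. Lett. 62 (1989).
7. R. Bartnik, *Mass and 3-metrics of non-negative scalar curvature*, Proc. ICM Beijing 2002, vol. II.
8. H. Bray, *Proof of the Riemannian Penrose inequality using the positive mass theorem*, J. Differential Geom. 59 (2001).
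9. H. Bray, D. Kazaras, M. Khuri, D. Stern, *Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds*, J. Geom. Anal. 32 (2022); arXiv:1911.06754.
10. J. Corvino, *Scalar curvature deformation and a gluing construction for the Einstein constraint equations*, Comm. Math. Phys. 214 (2000).
11. C. Dong, A. Song, *Stability of Euclidean 3-space for the positive mass theorem*, Invent. Math. 239 (2025).
12. G. Friesecke, R. James, S. Müller, *A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity*, Comm. Pure Appl. Math. 55 (2002).
13. P. Hajłasz, *Sobolev spaces on an arbitrary metric space*, Potential Anal. 5 (1996).
14. S. Hirsch, L.-H. Huang, *Monotonicity of causal Killing vectors and geometry of ADM mass minimizers*, arXiv:2510.10306.
15. S. Hirsch, D. Kazaras, M. Khuri, *Spacetime harmonic functions and the mass of 3-dimensional asymptotically flat initial data for the Einstein equations*, J. Differential Geom. 122 (2022).
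16. L.-H. Huang, D. Lee, *Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar*, J. Differential Geom. 126 (2024).
17. G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).
18. P. Miao, *Positive mass theorem on manifolds admitting corners along a hypersurface*, Adv. Theor. Math. Phys. 6 (2002).
19. D. Wiygul, *The Bartnik–Bray outer mass of small metric spheres in time-symmetric 3-slices*, arXiv:1609.09460.
20. D. Wiygul, *Second-order mass estimates for static vacuum metrics with small Bartnik data*, arXiv:2110.12771.
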